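\documentclass[letterpaper, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Sym}{\mathfrak{S}}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conv}[thm]{Convention}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
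\newtheorem{obs}[thm]{Observation}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Index and degree of a random outer automorphism]{The index and the algebraic degree of a random outer automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random outer automorphism of the free group of rank $N \ge 3$ has a train track representative on the rose, and that its attracting tree has a single orbit of branch points, which are trivalent. In particular, principal and lone axis automorphisms are exponentially rare. This answers two questions of Kapovich, Maher, Pfaff and Taylor, and disproves their prediction that principal automorphisms occur with positive probability. The same holds for counting in any word metric. For random walks with a finite moment of some order, we further prove that the forward and backward expansion factors have degree exactly $N$ and joint Galois group $\Sym_N \times \Sym_N$.

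\noindent{\bf MSC classes:} 20E36, 20F65, 57M60, 60G50, 11R32
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

This article concerns the fine structure of a typical element of $\Out(F_N)$. Our starting point is the work of Choi \cite{Cho22}. He showed that a random outer automorphism and its inverse have different expansion factors, as Handel and Mosher had suggested in \cite{HM07}.

A fully irreducible $\phi \in \Out(F_N)$ has an expansion factor $\lambda(\phi)$ and an attracting $\R$-tree $T_+(\phi)$. When $\phi$ is atoroidal, $F_N$ acts freely on this tree, and the \emph{(rotationless) index} of $\phi$ is
\[
i(\phi) = \sum_{p} \Big(1 - \frac{\operatorname{val}(p)}{2}\Big),
\]
where $p$ runs over the orbits of branch points. It is a half-integer between $1-N$ and $-1/2$ \cite{GL95}. We call $\phi$ \emph{tripodal} if:
\begin{itemize}
\item $\phi$ is atoroidal and fully irreducible;
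\item $\phi$ has a train track representative on the $N$-petal rose with exactly three gates, and
\item $T_+(\phi)$ has exactly one orbit of branch points, and they have valence $3$.
\end{itemize}
A tripodal automorphism has index $-1/2$, so its attracting tree branches as little as possible. Its expansion factor is an eigenvalue of an $N \times N$ integer matrix.

\begin{conv}\label{conv:main}
The following notation is fixed for the whole article: \begin{itemize}
\item $N \ge 3$ and $G = \Out(F_N)$;
\item $\mu$ is an \emph{admissible} probability measure on $G$, i.e., its support generates $G$ as a semigroup;
\item $Z_n = g_1 \cdots g_n$, where the $g_i$ are independent with law $\mu$;
\item $o$ is the standard rose in Outer space $CV_N$, and $d$ is the Lipschitz metric.
\end{itemize}
\end{conv}

Our first theorem determines the index of a random outer automorphism. It requires no moment condition.

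\begin{theorem}[Generic index]\label{thm:index}
Let $(Z_n)_n$ be as in Convention \ref{conv:main}. Then there exists $K>0$ such that, for all $n$,
\[
\Prob\big( \textrm{$Z_n$ and $Z_n^{-1}$ are tripodal} \big) \ge 1 - Ke^{-n/K}.
\]
\end{theorem}

This is the opposite of what happens on surfaces. By Gadre and Maher \cite{GM18}, a random pseudo-Anosov lies in the principal stratum, where the number of singularities is maximal. The corresponding \emph{principal} elements of $\Out(F_N)$ have $2N-3$ orbits of branch points. Building on \cite{AKKP19}, Kapovich, Maher, Pfaff and Taylor \cite{KMPT22a} proved that $Z_n$ is ageometric and that all branch points of $T_+(Z_n)$ are trivalent, with probability tending to $1$. Choi \cite{Cho22} removed their boundedness assumption and obtained an exponential rate.

These results leave the number of orbits undetermined. In \cite[Section 1.3]{KMPT22a}, the authors ask whether a random automorphism is principal, and whether it has a lone axis. They expect negative answers, but predict that principal automorphisms have positive asymptotic probability. Their experiments suggested that several values of the index do. An ageometric automorphism that is principal or has a lone axis has index $\frac32 - N$ \cite{MP16}, so we obtain:

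\begin{cor}\label{cor:principal}
The probability that $Z_n$ is principal, has a lone axis, or has any index other than $-1/2$ decays exponentially in $n$.
\end{cor}

Our second theorem describes the expansion factors. In general their algebraic degree is at most $3N-3$ \cite{GL95}. We write $\Sym_N$ for the symmetric group.

\begin{theorem}[Generic expansion factors]\label{thm:galois}
Let $(Z_n)_n$ be as in Convention \ref{conv:main}, and suppose that $\E[d(o, g_1 o)^{\eta}] < \infty$ for some $\eta>0$. Then there exists $K>0$ such that the following hold with probability at least $1 - Ke^{-n/K}$:
\begin{enumerate}
\item $\lambda(Z_n)$ and $\lambda(Z_n^{-1})$ have degree exactly $N$ over $\Q$;
\item the Galois closure of $\Q\big(\lambda(Z_n), \lambda(Z_n^{-1})\big)$ has Galois group $\Sym_N \times \Sym_N$;
\item the norms of $\lambda(Z_n)$ and $\lambda(Z_n^{-1})$ are odd integers of absolute value at least $e^{n/K}$.
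\end{enumerate}
\end{theorem}

The characteristic polynomial of $Z_n$ on $H_1(F_N)$ was studied by Rivin \cite{Riv08}. It also has degree $N$, but its roots are units, so by (3) the expansion factor is not among them. Theorem \ref{thm:galois} gives an arithmetic answer to the question of Handel and Mosher.

\begin{cor}\label{cor:mismatch}
Under the assumptions of Theorem \ref{thm:galois}, outside an event of exponentially small probability, $\Q(\lambda(Z_n)) \cap \Q(\lambda(Z_n^{-1})) = \Q$ and the ratio $\log \lambda(Z_n) / \log \lambda(Z_n^{-1})$ is transcendental.
\end{cor}

For comparison, \cite{Cho22} shows that $|\log \lambda(Z_n) - \log \lambda(Z_n^{-1})|$ tends to infinity in probability, without a moment condition and without a rate.

Theorem \ref{thm:index} has two companions. The first concerns the harmonic measure on $\partial CV_N$. A typical tree was shown to be trivalent and non-geometric in \cite{KMPT22b}.

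\begin{theorem}\label{thm:tree}
Let $(Z_n)_n$ be as in Convention \ref{conv:main}. Almost surely, $(Z_n o)_n$ accumulates at a free $F_N$-tree with exactly one orbit of branch points, of valence $3$.
\end{theorem}

When $\mu$ has finite first moment, $Z_n o$ converges almost surely \cite{NPR14}, and Theorem \ref{thm:tree} describes the limit. The second companion concerns counting.

\begin{theorem}\label{thm:count}
Let $B_S(n)$ be the ball of radius $n$ for a finite symmetric generating set $S$ of $\Out(F_N)$, $N \ge 3$. Then there exists $K>0$ such that
\[
\frac{\#\{ \phi \in B_S(n) : \textrm{$\phi$ and $\phi^{-1}$ are tripodal}\}}{\# B_S(n)} \ge 1 - Ke^{-n/K}.
\]
\end{theorem}

In this model, Choi \cite{Cho25} proved that triangular fully irreducibles are generic. Ding and Yang \cite{DY26} proved that fully irreducibles are exponentially generic, and we use their results. Theorem \ref{thm:count} bounds the generic degree by $N$. We do not prove the counting version of Theorem \ref{thm:galois}.

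All four theorems rest on one deterministic statement, Theorem \ref{thm:stable}. We fix three gates on the rose and consider the semigroup of train track maps that preserve them. We show that membership in this semigroup is an open condition at infinity: it contains \emph{every} $\phi$ for which $\phi^{-1} o$ and $\phi o$ lie in two suitable open subsets of $\overline{CV}_N$. The underlying reason is that three directions in a tree always have a center, while a vertex of higher valence can split under perturbation. As a result, the transition matrix of $Z_n$ is exactly a long product of positive $N\times N$ matrices.

\subsection{Structure of the article}

Section \ref{section:prelim} collects standard facts. In Section \ref{section:semigroup} we introduce the semigroup, using the idea of legalizing maps due to Coulbois and Lustig \cite{CL15a, CL15b}. Section \ref{section:stability} contains the stability theorem. In Section \ref{section:generic} we combine it with a version of Gou\"ezel's pivoting \cite{Gou22} to prove Theorems \ref{thm:index} and \ref{thm:tree}, and we prove Theorem \ref{thm:count}. In Section \ref{section:galois} we compute the Zariski closure of the transition matrices and deduce Theorem \ref{thm:galois} by a sieve.

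\section{Preliminaries}\label{section:prelim}

\subsection{Words}

Let $r = N-1 \ge 2$ and fix a basis $\A = \{a_1, \ldots, a_r, b\}$ of $F_N$. A \emph{letter} is an element of $\A^{\pm 1}$. We identify elements of $F_N$ with reduced words, and write $|w|$ for the length and $\|w\|$ for the cyclically reduced length. For $\Phi \in \Aut(F_N)$ we set $|\Phi| := \sum_{x \in \A} |\Phi(x)|$. Automorphisms are composed as functions.

\begin{fact}[Bounded cancellation; {\cite{Coo87}, \cite[Lemma 3.1]{BFH97}}]\label{fact:BCC}
If the concatenation $uv$ is reduced, then at most $|\Phi|$ letters of $\Phi(u)$ cancel in the product $\Phi(u)\Phi(v)$.
\end{fact}

\subsection{Outer space}

The compactification $\overline{CV}_N$ is a compact metrizable space. Its points are projective classes $[T]$ of minimal very small $F_N$-trees, topologized by the translation length functions $\|\cdot\|_T$. We use the right action given by $\|w\|_{Tg} = \|g(w)\|_T$, and we also write $o$ for the Cayley tree of $(F_N, \A)$. The left action in the introduction is $go := og^{-1}$. In a tree, $(x, y)_p$ denotes the Gromov product, i.e., the length of $[p, x] \cap [p, y]$.

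Let $d^{sym}(x, y) = d(x, y) + d(y, x)$. On the orbit of $o$, it is at most a constant multiple of $d$ \cite{AKB12}. The numbers $\log \lambda(\phi^{\pm 1})$ are the two translation lengths of a fully irreducible $\phi$, so
\begin{equation}\label{eqn:lambdaBound}
\log \lambda(\phi) + \log \lambda(\phi^{-1}) \le d^{sym}(o, \phi o).
\end{equation}

\begin{fact}\label{fact:iwip}
Let $\psi \in G$ be fully irreducible, with attracting tree $T_+ = T_+(\psi)$ and repelling tree $T_- = T_-(\psi) := T_+(\psi^{-1})$.
\begin{enumerate}
\item {\rm \cite{LL03}} We have $[T_+] \ne [T_-]$ and $T_{\pm}\psi^{\pm 1} = \lambda(\psi^{\pm 1}) T_{\pm}$. As $k \to +\infty$, $[T\psi^{\pm k}] \to [T_\pm]$ uniformly on compact subsets of $\overline{CV}_N \setminus \{[T_\mp]\}$.
\item {\rm \cite{BFH97, KL11}} The stabilizers of $[T_+]$ and $[T_-]$ contain $\langle \psi \rangle$ with finite index.
\item {\rm \cite{KL10}} If $\psi$ is atoroidal, there exists $\epsilon>0$ such that $\|w\|_{T_+} + \|w\|_{T_-} \ge \epsilon \|w\|$ for all $w \in F_N$.
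\end{enumerate}
\end{fact}

\begin{lem}\label{lem:converge}
Let $T$ be the attracting or repelling tree of a fully irreducible, and suppose that $[o\phi_n] \to [T]$.
\begin{enumerate}
\item For each $p \in T$ there exist representatives $\Phi_n \in \Aut(F_N)$ of $\phi_n$ and numbers $c_n \to \infty$ such that $|\Phi_n(u)|/c_n \to d_T(p, up)$ for all $u \in F_N$.
\item For each $g \in G$, we have $[og\phi_n] \to [T]$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $T = T_+(\psi)$. Choose $c_n$ with $c_n^{-1} o\phi_n \to T$. For $w \ne 1$ we have $\|\psi^{-k}(w)\|_T \to 0$, whereas nontrivial elements have length at least $1/c_n$ in $c_n^{-1} o\phi_n$. Hence $c_n \to \infty$.

Convergence of length functions implies equivariant Gromov--Hausdorff convergence \cite{Pau89}. So there are points $p_n \in c_n^{-1} o\phi_n$ whose displacement under each $u$ converges to $d_T(p, up)$. We may move $p_n$ to a nearest vertex. The choice of a base vertex is the choice of a representative of $\phi_n$, and (1) follows.

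The length functions of $og$ and $o$ agree up to a factor $C$. Hence each accumulation point of $[og\phi_n]$ has a representative $T'$ whose length function agrees with that of $T$ up to the factor $C$. The same is then true of $\lambda(\psi)^k T' \psi^{-k}$ for all $k$. If $[T'] \ne [T]$, Fact \ref{fact:iwip}(1) shows that the length functions of $T_-(\psi)$ and $T$ are comparable. This is false: if $\|w\|_T>0$, the length of $\psi^k(w)$ tends to $\infty$ in $T$ and to $0$ in $T_-(\psi)$.
\end{proof}

\section{The three-gate semigroup}\label{section:semigroup}

\subsection{Legal words}

We divide the letters into three \emph{gates}:
\[
\Gamma_1 = \{a_1, \ldots, a_r\}, \quad \Gamma_2 = \{a_1^{-1}, \ldots, a_r^{-1}\}, \quad \Gamma_3 = \{b, b^{-1}\}.
\]
A word $x_1 \cdots x_m$ \emph{crosses the turns} $\{x_j^{-1}, x_{j+1}\}$. A turn is \emph{legal} if its letters lie in different gates. Thus there are three \emph{kinds} of legal turns, one for each pair of gates. A word is \emph{legal} if all the turns it crosses are legal. Subwords and inverses of legal words are legal. A nonempty word $w$ is \emph{cyclically legal} if the concatenation $ww$ is legal.

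\begin{definition}\label{dfn:S}
Let $\Sg$ be the set of $f \in \Aut(F_N)$ for which there is a permutation $\sigma$ of $\{1, 2, 3\}$ such that, for each $i$ and $x \in \Gamma_i$, the word $f(x)$ is legal and begins with a letter of $\Gamma_{\sigma(i)}$. We say that $f \in \Sg$ is:
\begin{itemize}
\item \emph{legalizing} if $f(uv)$ is legal whenever $u$ and $v$ are legal;
\item \emph{full} if each $f(x)$ involves every element of $\A$ and crosses legal turns of all three kinds.
\end{itemize}
Let $\Sg^*$ be the set of elements of $\Sg$ that are legalizing and full.
\end{definition}

Legalizing maps are a variant of those introduced by Coulbois and Lustig \cite{CL15a}, who used them to realize prescribed index lists \cite{CL15b}.

Applying $f \in \Sg$ to a legal word creates no cancellation and yields a legal word. Hence $\Sg$ is a monoid. A product in $\Sg$ is legalizing as soon as one factor is, and it is full as soon as one factor is. For the latter, note that each $f \in \Sg$ permutes the kinds of turns, and that the words $f(x)$ together involve all of $\A$. A legalizing map sends a product of $2j$ legal words to a product of $j$ legal words. Therefore:

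\begin{obs}\label{obs:legalize}
If $f_1, \ldots, f_k \in \Sg^*$ and $|w| \le 2^k$, then $f_k \cdots f_1(w)$ is legal.
\end{obs}

The map $\Sg \to G$ is injective. Indeed, each $f \in \Sg$ sends $a_1^{\infty}, a_1^{-\infty}, ba_1^{\infty}$ to three boundary points whose center in the Cayley tree is $1$. Composing $f$ with conjugation by $u$ moves this center to $u$. We therefore regard $\Sg$ also as a subset of $G$.

Let $\langle w \rangle \in \Z^N$ count the occurrences of each basis element in $w$, regardless of sign. The \emph{transition matrix} $M(f)$ of $f \in \Sg$ has columns $\langle f(x) \rangle$, $x \in \A$. For legal $w$ we have $\langle f(w) \rangle = M(f) \langle w \rangle$. Since signs are invisible modulo $2$, we obtain:

\begin{obs}\label{obs:matrix}
For $f, g \in \Sg$ we have $M(fg) = M(f)M(g)$. Modulo $2$, $M(f)$ is the matrix of $f$ on $H_1(F_N; \F_2)$. In particular, $\det M(f)$ is odd.
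\end{obs}

\subsection{Examples}

Let $y = a_2 b a_2$ and $z = b a_1 b$. Then $\{y, z, a_2, \ldots, a_r\}$ is a basis of $F_N$. For $t \ge 0$, define $\theta_t$ by
\[
\theta_t(a_1) = y, \quad \theta_t(a_2) = y z a_2^{t}, \quad \theta_t(b) = z a_2 z^{-1}, \quad \theta_t(a_i) = a_i \ \ (i \ge 3).
\]
Its image contains $y$ and $za_2^t$, hence $a_2 = (za_2^t)^{-1} \theta_t(b) (za_2^t)$, and hence $z$. So $\theta_t$ is an automorphism, and by inspection $\theta_t \in \Sg$ for $t \ge 1$. The matrix $M(\theta_t)$ is the direct sum of an identity matrix and the following block in the coordinates $(a_1, a_2, b)$:
\begin{equation}\label{eqn:theta}
\begin{pmatrix} 0 & 1 & 2 \\ 2 & t+2 & 1 \\ 1 & 3 & 4 \end{pmatrix}, \qquad \textrm{so that} \quad \det M(\theta_t) = 1-2t.
\end{equation}

We have $\theta_t = D^t \theta_0$, where $D$ is the Nielsen move $z \mapsto z a_2$ in the basis $\{y, z, a_2, \ldots, a_r\}$. This move is a commutator of the moves $z \mapsto zy$ and $y \mapsto ya_2$. It has infinite order in $G$, and none of its powers is fully irreducible. With Fact \ref{fact:iwip}(2), this gives:

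\begin{obs}\label{obs:D}
The $\theta_t$ lie in a single coset of $[G, G]$. No conjugate of a nontrivial power of $D$ fixes $[T_+(\psi)]$ or $[T_-(\psi)]$ for any fully irreducible $\psi$.
\end{obs}

\begin{lem}\label{lem:nonempty}
The set $\Sg^*$ is nonempty.
\end{lem}

\begin{proof}
Let $\mathbf{a} = a_1 \cdots a_r$. Define $\iota, \kappa \in \Sg$ by $\iota(a_i) = a_i^{-1}$, $\iota(b) = b$ and
\[
\kappa(a_1) = \mathbf{a}, \quad \kappa(a_{i+1}) = a_1 \cdots a_i \, b\, \mathbf{a} \ \ (1 \le i < r), \quad \kappa(b) = b.
\]
We claim that $\kappa \theta_1 \kappa \iota \kappa \in \Sg^*$. Each $\theta_1(x)$ involves some $a_i$ with $i \ge 2$. For such $i$, the word $\kappa(a_i)$ involves all of $\A$ and all kinds of turns. So $\kappa\theta_1$ is full, and it remains to show that $\theta_1 \kappa \iota \kappa$ is legalizing.

Say that a pair $(u, v)$ of legal words has \emph{type $j$} if, after their longest common prefix, both words continue with letters of $\Gamma_j$. A pair has no type exactly when $u^{-1}v$ is legal, and this property is preserved by $\Sg$. To find the type of the image of a pair, we may first delete the common prefix. Consider the effect of $\kappa$.
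\begin{itemize}
\item A pair of type $1$ loses its type. Indeed, any two of the words $\kappa(a_i)$ diverge at $b$ and a letter of $\Gamma_1$.
\item A pair of type $3$ remains of type $3$.
\item A pair of type $2$ does not acquire type $1$. We may assume that $u$ begins with $a_{i+1}^{-1}$ for some $1 \le i < r$, so that $\kappa(u)$ begins with $\mathbf{a}^{-1} b^{-1} a_i^{-1}$. The word $\kappa(v)$ begins with $\mathbf{a}^{-1}$, and it suffices to see that it does not continue with $b^{-1}a_i^{-1}$. This is clear unless $v$ begins with $a_1^{-1}$. In that case it holds because the $\kappa$-image of each letter either equals $b^{\pm 1}$ or begins with $a_1$ or $a_r^{-1}$.
\end{itemize}
Since $\iota$ exchanges types $1$ and $2$, only type $3$ can occur after applying $\kappa \iota \kappa$. Finally, $\theta_1(b)$ and $\theta_1(b^{-1})$ diverge at $a_2$ and $a_2^{-1}$, so $\theta_1$ removes type $3$.
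\end{proof}

\subsection{Limit trees}

\begin{lem}\label{lem:tree}
Let $f_1, f_2, \ldots \in \Sg^*$, let $\Phi_k = f_k \cdots f_1$, and let $[T]$ be an accumulation point of $[o\Phi_k]$. Then $F_N$ acts freely on $T$. After rescaling $T$, there is a point $p \in T$ such that:
\begin{enumerate}
\item along a subsequence, $|\Phi_k(u)|/|\Phi_k| \to d_T(p, up)$ for all $u \in F_N$;
\item for letters $x$ and $x'$, $(xp, x'p)_p>0$ if and only if they lie in the same gate;
\item $p$ has valence $3$, and every branch point of $T$ lies in the orbit of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a subsequence along which $[o\Phi_k] \to [T]$ and $|\Phi_k(u)|/|\Phi_k|$ has a limit $\ell(u)$ for every $u$. Note that $\sum_{x \in \A} \ell(x) = 1$. The pseudometric $\ell(u^{-1}v)$ on $F_N$ is $0$-hyperbolic. So there is an $F_N$-tree $T'$, spanned by the orbit of a point $p$, with $d_{T'}(p, up) = \ell(u)$. Its translation length function $\max\{0, \ell(u^2) - \ell(u)\}$ is the limit of those of $o\Phi_k / |\Phi_k|$.

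Put $\ell_k = \ell \circ \Phi_k^{-1}$ for $k \ge 0$. Since the $f_j$ create no cancellation in legal words, the $\ell_k$-length of a legal word is the sum of the $\ell_k$-lengths of its letters. Since $f_{k+1}$ is full and $\ell \not\equiv 0$, every letter $x$ satisfies
\[
\ell_k(x) = \ell_{k+1}(f_{k+1}(x)) \ge \sum_{x' \in \A} \ell_{k+1}(x') > 0.
\]

Given $u \ne 1$, Observation \ref{obs:legalize} provides $k$ such that $\Phi_k(u^2)$ is legal. The cyclic reduction $w$ of $\Phi_k(u)$ is then cyclically legal, so $\|u\|_{T'} = \ell_k(w) > 0$. Thus the action is free. It is minimal because $p$ lies on the axis of $a_1$. Hence we can identify $T'$ with $T$.

Suppose that $\Phi_k(u)$, $\Phi_k(v)$ and $\Phi_k(u^{-1}v)$ are legal. By additivity,
\begin{equation}\label{eqn:prefix}
(up, vp)_p = \ell_k\big(\textrm{longest common prefix of $\Phi_k(u)$ and $\Phi_k(v)$}\big).
\end{equation}
If $\Phi_k(u)$ and $\Phi_k(v)$ begin in the same gate, then they begin with the same letter, as $\Phi_k(u^{-1}v)$ is legal. So \eqref{eqn:prefix} is positive exactly when the two words begin in the same gate. Taking $k=1$ gives (2), and $p$ has valence at least $3$.

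Every direction at a point of $T$ contains a point of the orbit of $p$. Among four nontrivial elements, two have $\Phi_k$-images beginning in the same gate. Taking $k$ large, we see that $p$ has valence exactly $3$.

Finally, each branch point is the center of some triple $u_1p, u_2p, u_3p$. Choose $k$ such that all $\Phi_k(u_i^{-1}u_j)$ are legal. The center of the three vertices $\Phi_k(u_i)$ of the Cayley tree is a vertex, say $\Phi_k(u)$. The words $\Phi_k(u^{-1}u_i)$ are legal and no two of them share a first letter. By \eqref{eqn:prefix}, the center of $u_1p, u_2p, u_3p$ is $up$.
\end{proof}

\begin{prop}\label{prop:tripodal}
Every $\psi \in \Sg^*$ is tripodal, and $\lambda(\psi)$ is the Perron--Frobenius eigenvalue of the positive matrix $M(\psi)$.
\end{prop}

\begin{proof}
The automorphism $\psi$ defines a train track map on the rose. Two letters of one gate have images with the same first letter, because $\psi$ is legalizing. Hence the gates of this map are $\Gamma_1, \Gamma_2, \Gamma_3$. Under iteration, every nontrivial conjugacy class becomes cyclically legal, and then grows at the rate of the Perron--Frobenius eigenvalue. In particular $\psi$ is atoroidal. By Lemma \ref{lem:tree}, it remains to prove full irreducibility. The argument is standard (cf. \cite{BFH97, CL15a}).

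Suppose that a proper free factor $A \neq 1$ has a $\psi$-periodic conjugacy class. Let $T_A$ be its minimal subtree in the Cayley tree. As $A$ is finitely generated and malnormal, the translates of $T_A$ by distinct cosets have overlaps of bounded diameter. By iterating an element of $A$, we find a cyclically legal word $w$, involving all of $\A$ and all kinds of turns, such that $\psi^j(w)$ is conjugate into $A$ for infinitely many $j$. Take such a $j$ large.

For an edge $e = [u, ux]$ of the Cayley tree, consider the long segment $[\psi^j(u), \psi^j(ux)]$. The edge $e$ lies on the axis of a conjugate of $w$, so this segment lies in a translate of $T_A$. The translate is unique, and we assign it to $e$. Edges on one such axis receive the same translate. So do edges leaving a vertex through one gate, since their segments have a long overlap. Any two gates at a vertex are joined by such an axis, so all edges receive the same translate. Then $T_A$ is the whole tree and $A$ has finite index, a contradiction.
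\end{proof}

\section{Stability}\label{section:stability}

\subsection{The stability theorem}

\begin{definition}\label{dfn:stable}
Let $\psi$ be fully irreducible. A sequence $(\phi_n)_n$ in $G$ \emph{approaches $\psi$} if $[o\phi_n] \to [T_+(\psi)]$ and $[o\phi_n^{-1}] \to [T_-(\psi)]$. A set $H \subseteq G$ is \emph{stable at $\psi$} if every sequence approaching $\psi$ eventually lies in $H$.
\end{definition}

Equivalently, there are neighborhoods $U_\pm$ of $[T_\pm(\psi)]$ such that
\begin{equation}\label{eqn:open}
\big\{ \phi \in G : [o\phi] \in U_+, \ [o\phi^{-1}] \in U_- \big\} \subseteq H.
\end{equation}

\begin{thm}\label{thm:stable}
The semigroup $\Sg^*$ is stable at each of its elements.
\end{thm}

For the proof, fix $\psi \in \Sg^*$ and let $T_\pm = T_\pm(\psi)$. Choose the scale of $T_+$ and the point $p_+ \in T_+$ by Lemma \ref{lem:tree}, with $f_k = \psi$ for all $k$. Choose any $p_- \in T_-$, and put $\ell_\pm(u) = d_{T_\pm}(p_\pm, up_\pm)$. The first convergence in Definition \ref{dfn:stable} will give an immersion on legal words, and the second will make its image legal.

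\begin{lem}\label{lem:immersion}
Suppose that $[o\phi_n] \to [T_+]$. For large $n$, $\phi_n$ has a representative $\Phi_n$ with the following property: for letters $x$ and $x'$, the words $\Phi_n(x)$ and $\Phi_n(x')$ begin with the same letter if and only if $x$ and $x'$ lie in the same gate.
\end{lem}

\begin{proof}
Lemma \ref{lem:converge} gives representatives $\Psi_n$ with $|\Psi_n(u)|/c_n \to \ell_+(u)$. By Lemma \ref{lem:tree}(2), there is $\epsilon>0$ with the following property. For large $n$, the longest common prefix of $\Psi_n(x)$ and $\Psi_n(x')$ has length at least $\epsilon c_n$ if $x$ and $x'$ lie in one gate, and length $o(c_n)$ otherwise.

Pick $x_i \in \Gamma_i$, and let $q_n$ be the center of the three vertices $\Psi_n(x_i)$ of the Cayley tree. Then $|q_n| = o(c_n)$. The vertices $\Psi_n(x_i)$ lie in three different directions at $q_n$, at distance at least $\epsilon c_n/2$. The vertex $\Psi_n(x_i)q_n$ is $o(c_n)$-close to $\Psi_n(x_i)$, so it lies in the same direction.

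Put $\Phi_n(u) = q_n^{-1} \Psi_n(u) q_n$. We have shown that the words $\Phi_n(x_i)$ begin with three different letters. Moreover, we still have $|\Phi_n(u)|/c_n \to \ell_+(u)$. Hence $\Phi_n(x)$ and $\Phi_n(x_i)$ have a nonempty common prefix for each $x \in \Gamma_i$ and large $n$.
\end{proof}

\begin{lem}\label{lem:legal}
Suppose that $[o\phi_n^{-1}] \to [T_-]$, and let $1 \ne w \in F_N$. For large $n$, the conjugacy class $\phi_n(w)$ is represented by a cyclically legal word.
\end{lem}

\begin{proof}
Every reduced word can be extended by one letter to a cyclically reduced word. So Fact \ref{fact:iwip}(3) implies that $\ell_+(u) + \ell_-(u) \to \infty$ as $|u| \to \infty$. Let $B = \sum_{x \in \A} \ell_-(x)$, and choose $L$ such that $\ell_+>2$ on the finite set
\[
W := \{ u \in F_N : |u| = L, \ \ell_-(u) \le 3B \}.
\]
By Lemma \ref{lem:tree}(1) and Observation \ref{obs:legalize}, there exists $m$ such that:
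\begin{enumerate}
\item[(a)] $|\psi^m(u)| > 2|\psi^m|$ for all $u \in W$;
\item[(b)] $\psi^m(v)$ is legal for all $v$ of length $2L$.
\end{enumerate}

We have $[o\phi_n^{-1}\psi^m] \to [T_-]$. Let $\Psi_n$ be representatives of $\phi_n^{-1}\psi^m$ such that $|\Psi_n(u)|/c_n \to \ell_-(u)$, where $c_n \to \infty$. Let $w_n$ be a cyclically reduced word conjugate to $\Psi_n^{-1}(w)$.

We claim that, for large $n$, each subword $u$ of length $L$ of the bi-infinite word $\cdots w_n w_n \cdots$ belongs to $W$. Such a $u$ is a prefix of a cyclic permutation $v$ of $w_n^L$. Write $\Psi_n(v) = s v' s^{-1}$ in reduced form, with $v'$ cyclically reduced. Then $|v'| = L\|w\|$. As $vv$ is reduced, Fact \ref{fact:BCC} gives $|s| \le |\Psi_n|$. Applying it again to the prefix $u$ of $v$, we obtain
\[
|\Psi_n(u)| \le |\Psi_n(v)| + |\Psi_n| \le 3|\Psi_n| + L\|w\|.
\]
If $u$ occurs for infinitely many $n$, dividing by $c_n$ gives $\ell_-(u) \le 3B$. There are finitely many words of length $L$, so the claim follows.

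Now cut $\cdots w_n w_n \cdots$ into consecutive pieces $u_i \in W$. By Fact \ref{fact:BCC}, $\psi^m(u_i)$ loses at most $|\psi^m|$ letters to each of its two neighbors. By (a), a nonempty middle part survives. These middle parts form a reduced bi-infinite word, which is read along the axis of $\psi^m(w_n)$. Each of its turns is crossed by some $\psi^m(u_i u_{i+1})$, and is legal by (b). Since $\psi^m(w_n)$ represents $\phi_n(w)$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $(\phi_n)_n$ approach $\psi$, and let $n$ be large. Since $[o\phi_n\psi^{-1}] \to [T_+]$, the class $\phi_n\psi^{-1}$ has a representative $\Phi_n$ as in Lemma \ref{lem:immersion}. Let $e_i$ be the first letter of $\Phi_n(x)$ for $x \in \Gamma_i$.

The word $w_0 = a_1 \cdots a_r b$ is cyclically legal. Read cyclically, it crosses turns of all three kinds. As $e_1, e_2, e_3$ are distinct, the concatenation $\Phi_n(a_1) \cdots \Phi_n(a_r)\Phi_n(b)$ is cyclically reduced, and read cyclically it crosses every turn $\{e_i, e_j\}$ with $i \neq j$. By Lemma \ref{lem:legal} for $w = \psi^{-1}(w_0)$, it is cyclically legal. Hence each $\Phi_n(x)$ is legal, and $e_1, e_2, e_3$ lie in different gates. This means that $\Phi_n \in \Sg$, so $\phi_n \in \Sg \psi \subseteq \Sg^*$.
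\end{proof}

\subsection{Inverses and Schottky pairs}

We next arrange to treat an element and its inverse together.

\begin{prop}\label{prop:twoSided}
There exist $c \in G$ and $\psi \in \Sg^*$ such that the semigroup
\[
\mathcal{H} := \{ \phi \in \Sg^* : c^{-1}\phi^{-1}c \in \Sg^* \}
\]
contains $\psi$ and is stable at $\psi$.
\end{prop}

\begin{proof}
Take $f \in \Sg^*$ by Lemma \ref{lem:nonempty}. The move $D$ fixes neither $[T_+(f)]$ nor $[T_-(f)]$. By repeated use of Fact \ref{fact:iwip}(1), the sequences
\[
f^k D f^{-2k} D f^k \quad \textrm{and} \quad f^k D^{-1} f^{-2k} D^{-1} f^k
\]
both approach $f$. For large $k$ both elements lie in $\Sg^*$, by Theorem \ref{thm:stable}; call them $\psi$ and $\psi'$. The product defining $\psi'$ is a cyclic rearrangement of that for $\psi^{-1}$. Hence $\psi' = c^{-1}\psi^{-1}c$ for some $c$, and $[T_\pm(\psi')] = [T_\mp(\psi) c]$.

If $(\phi_n)_n$ approaches $\psi$, then $(c^{-1}\phi_n^{-1}c)_n$ approaches $\psi'$ by Lemma \ref{lem:converge}(2). It remains to apply Theorem \ref{thm:stable} at $\psi$ and at $\psi'$.
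\end{proof}

From now on, $\mathcal{H}$, $\psi$ and $c$ are fixed. By Proposition \ref{prop:tripodal}, any conjugate of an element of $\mathcal{H}$ is tripodal and has a tripodal inverse. The following notion takes the place of the Schottky sets in \cite{Gou22, Cho22}.

\begin{definition}\label{dfn:Schottky}
A \emph{Schottky pair} for $H \subseteq G$ is a pair $(P, Q)$ of finite nonempty subsets of $G$, each contained in one coset of $[G, G]$, such that
\[
\#\{ (\alpha, \beta) \in P \times Q : \beta g \alpha \notin H \} \le 2^{-12} \, \#P \, \#Q \quad \textrm{for every $g \in G$.}
\]
\end{definition}

\begin{lem}\label{lem:Schottky}
The semigroup $\mathcal{H}$ has a Schottky pair with $P, Q \subseteq \Sg$.
\end{lem}

\begin{proof}
Let $U_\pm$ be as in \eqref{eqn:open}, and let $j$ range over $1, \ldots, 2^{13}$. For $i \ne j$, the elements $\theta_i^{-1}\theta_j$ and $\theta_i\theta_j^{-1}$ are conjugates of nontrivial powers of $D$. By Observation \ref{obs:D}, there are open neighborhoods $W_\pm$ of $[T_\pm(\psi)]$ such that the sets $W_-\theta_j^{-1}$ are pairwise disjoint, and so are the sets $W_+\theta_j$. Choose $k \geq 1$ such that $\psi^{\pm k}$ maps the complement of $W_\mp$ into $U_\pm$. Put $P = \{\theta_j\psi^k\}_j$ and $Q = \{\psi^k\theta_j\}_j$. Each of them lies in one coset of $[G,G]$.

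Given $g$ and $\beta$, the point $[o\beta g]$ lies in at most one $W_-\theta_j^{-1}$. So $[o\beta g\alpha] \in U_+$ for all but at most one $\alpha \in P$. In the same way, given $g$ and $\alpha$, we have $[o(\beta g \alpha)^{-1}] \in U_-$ for all but at most one $\beta \in Q$. The proportion of bad pairs is therefore at most $2 \cdot 2^{-13}$.
\end{proof}

\section{Genericity}\label{section:generic}

\subsection{Pivoting}

The next proposition adapts Gou\"ezel's pivotal times \cite{Gou22}, in the cyclic form that Choi uses for translation lengths \cite{Cho22}. Here alignment is replaced by membership in a semigroup, which shortens the proof.

\begin{prop}\label{prop:pivot}
Let $H \subseteq G$ be a semigroup with a Schottky pair, and let $V \subseteq H$ be a finite nonempty set contained in one coset of $[G, G]$. Then there exist $K>0$ and a realization of $(Z_n)_n$ with the following properties.
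\begin{enumerate}
\item For each $n$ there is an event $A_n$ with $\Prob(A_n) \ge 1 - Ke^{-n/K}$ and a countable partition of $A_n$. On each part, $Z_n$ is conjugate to
\[
v_1 h_1 v_2 h_2 \cdots v_l h_l \in H,
\]
where $l \ge n/K$ and $h_1, \ldots, h_l \in H$ are constant, and $v_1, \ldots, v_l$ are conditionally independent and uniform on $V$.
\item Almost surely, there are times $t_1 < t_2 < \ldots$ with $Z_{t_i}^{-1}Z_{t_{i+1}} \in H$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(P, Q)$ be the Schottky pair and let $e = \gcd\{m \ge 1 : 1 \in \supp \mu^{*m}\}$. Since $\mu$ is admissible, sending $g \in \supp\mu^{*m}$ to $m \bmod e$ defines a homomorphism $G \to \Z/e\Z$. Moreover, $g \in \supp \mu^{*m}$ for all large $m$ in this residue class. Hence there exist $m_1, m_2, m_3$ and $\epsilon>0$ such that
\[
\mu^{*m_1} \times \mu^{*m_2} \times \mu^{*m_3} \ge \epsilon \cdot (\textrm{uniform measure on $P \times V \times Q$}).
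\]
Divide the steps into blocks of length $m = m_1+m_2+m_3$. Using additional randomness, we can \emph{mark} each block independently with probability $\epsilon$, in such a way that the three subproducts of a marked block are uniform on $P \times V \times Q$.

Suppose that $k$ marked blocks are completed by time $n$. Outside an event of exponentially small probability, $k \ge \max\{4, \epsilon n/2m\}$. Condition on the positions of these blocks and on the other steps up to time $n$. Then
\[
Z_n = w_0 (\alpha_1 v_1 \beta_1) w_1 \cdots (\alpha_k v_k \beta_k) w_k,
\]
where the $w_i$ are fixed and the triples $(\alpha_i, v_i, \beta_i)$ are independent and uniform. Read this product cyclically. For $i \ne j$, let $g_{ij}$ be the subproduct that starts with $\beta_i$ and ends with $\alpha_j$. To \emph{test} $(i, j)$ is to ask whether $g_{ij} \in H$.

We build a list $J$, initially empty, in two stages.
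\begin{itemize}
\item Consider $j = 1, \ldots, k$ in turn. If $J$ is empty, append $j$. Otherwise test $(i, j)$, where $i$ is the last entry of $J$. If the test succeeds, append $j$. If it fails, \emph{cancel} $i$ and $j$: delete $i$ and discard $j$.
\item While $J$ has at least two entries, test $(i, j)$, where $i$ is the last entry and $j$ is the first. If the test succeeds, stop. If it fails, cancel $i$ and $j$ by deleting both.
\end{itemize}
Whenever $(i, j)$ is tested, all indices cyclically between $i$ and $j$ have already been cancelled. So $g_{ij} = \beta_i g \alpha_j$, where $g$ depends only on previously cancelled triples.

There are at most $2k$ tests, and thus at most $4^k$ possible sequences of outcomes. Each sequence determines the cancelled pairs $(i_1, j_1), \ldots, (i_t, j_t)$, which are disjoint. Fix the sequence and reveal the triples of these pairs in order. By Definition \ref{dfn:Schottky}, each event $g_{i_s j_s} \notin H$ has conditional probability at most $2^{-12}$. So the sequence has probability at most $2^{-12t}$, and
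\begin{equation}\label{eqn:pivot}
\Prob(\#J \le k/2) = \Prob(t \ge k/4) \le 4^k \cdot 2^{-3k} = 2^{-k}.
\end{equation}

Let $A_n$ be the event that $k$ is as large as above and that the final list $J = \{i_1 < \ldots < i_l\}$ has $l>k/2$. On $A_n$, $Z_n$ is conjugate to
\[
v_{i_1} g_{i_1 i_2} v_{i_2} g_{i_2 i_3} \cdots v_{i_l} g_{i_l i_1},
\]
and every factor $g_{ij}$ here lies in $H$. Partition $A_n$ according to $J$ and all the data except $(v_i)_{i \in J}$. No test involves any $v_i$ with $i \in J$, so changing them does not change the run of the procedure. Hence they are independent and uniform on each part. This proves (1).

For (2), run the first stage on the infinite sequence of marked blocks. By \eqref{eqn:pivot} and the Borel--Cantelli lemma, the length of the list tends to infinity almost surely. Entries are only deleted from the end, so the list converges to an infinite sequence $i_1 < i_2 < \ldots$. Let $t_s$ be the time at which $\alpha_{i_s}$ is completed. Then $Z_{t_s}^{-1}Z_{t_{s+1}} = v_{i_s} g_{i_s i_{s+1}} \in H$.
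\end{proof}

\subsection{Proofs of Theorems \ref{thm:index} and \ref{thm:tree}}

Apply Proposition \ref{prop:pivot}(1) to $H = \mathcal{H}$ and $V = \{\psi\}$, using Lemma \ref{lem:Schottky}. On $A_n$, the element $Z_n$ is conjugate into $\mathcal{H}$. This proves Theorem \ref{thm:index}.

If $(P, Q)$ is a Schottky pair for $\mathcal{H}$, then $(Q^{-1}, P^{-1})$ is one for $\mathcal{H}^{-1}$. Apply Proposition \ref{prop:pivot}(2) to $\mathcal{H}^{-1}$ and $V = \{\psi^{-1}\}$. We obtain times $t_i$ such that $f_i := Z_{t_{i+1}}^{-1}Z_{t_i} \in \Sg^*$. Then
\[
Z_{t_{k+1}} o = o Z_{t_{k+1}}^{-1} = (o f_k \cdots f_1) Z_{t_1}^{-1},
\]
and Theorem \ref{thm:tree} follows from Lemma \ref{lem:tree}. \qed

\subsection{Proof of Theorem \ref{thm:count}}

Let $\FF$ be the free factor graph, with a base vertex $x_0$. It is hyperbolic, $G$ acts on it coboundedly, and $\psi$ is a WPD loxodromic \cite{BF14}. Let $\xi_\pm = \lim_k \psi^{\pm k}x_0 \in \partial \FF$. We use three known results.

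\begin{enumerate}
\item[(i)] The coarse projection $CV_N \to \FF$ sends $og^{-1}$ uniformly near $gx_0$. Sequences in $CV_N$ that converge to the same arational tree, such as $T_+(\psi)$ or $T_-(\psi)$, have projections converging to the same point of $\partial \FF$ \cite{BR15}.
\item[(ii)] Let $E(\psi)$ be the maximal virtually cyclic subgroup containing $\psi$, and consider the quasi-lines $gE(\psi)x_0$, indexed by the cosets of $E(\psi)$. Their projections to one another have uniformly bounded diameter. For large $L$, they are the vertices of an unbounded quasi-tree $\mathcal{P}_L$, the projection complex, on which $G$ acts acylindrically. If two distinct vertices are not adjacent, then their projections to some third quasi-line are at distance at least $L - O(1)$ \cite{BBF15, BBFS19}.
\item[(iii)] Call a subset of $G$ \emph{exponentially generic} if the proportion of its complement in $B_S(n)$ decays exponentially. For any action of $G$ on a geodesic space with two independent strongly contracting WPD elements, the strongly contracting WPD elements are exponentially generic. For some $\epsilon>0$, so are the elements $g$ whose translation length on $\FF$ is at least $\epsilon$ times the word length of $g$ \cite[Theorem A and Corollary 1.2]{DY26}.
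\end{enumerate}

The action on $\mathcal{P}_L$ has two independent WPD loxodromics \cite{Osi16}. By (iii), the set $G_L$ of elements that are loxodromic on $\mathcal{P}_L$ and have translation length at least $L$ on $\FF$ is exponentially generic. It suffices to find $L$ such that each element of $G_L$, or its inverse, is conjugate into $\mathcal{H}$. Suppose instead that there is a counterexample $\phi_L \in G_L$ for every large integer $L$. The implicit constants below do not depend on $L$.

Since its translation length is large, $\phi_L$ preserves a uniform quasigeodesic $\gamma$ in $\FF$. Pick $x \in \gamma$ and a vertex $Y$ of $\mathcal{P}_L$ that passes uniformly near $x$. For some $j$, the vertices $Y$ and $\phi_L^jY$ are distinct and not adjacent. By (ii), the projections of $x$ and $\phi_L^j x$ to some quasi-line are $L - O(1)$ apart. So $\gamma$ fellow travels that quasi-line for length $L - O(1)$.

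After conjugating and possibly inverting $\phi_L$, we may assume that $\gamma$ passes uniformly near $\psi^{-k}x_0$, $x_0$ and $\psi^k x_0$, in this order along the direction of translation, where $k \to \infty$ with $L$. The translation length also tends to infinity, so $\phi_L^{\pm 1}x_0 \to \xi_\pm$.

We claim that $[o\phi_L^{-1}] \to [T_-(\psi)]$. If not, this sequence has an accumulation point $[T] \neq [T_-(\psi)]$, and $[T\psi^j] \to [T_+(\psi)]$. We can then choose $L_j \to \infty$ such that
\[
[o\phi_{L_j}^{-1}\psi^j] \to [T_+(\psi)] \quad \textrm{and} \quad \psi^{-j}\phi_{L_j}x_0 \to \xi_+.
\]
On the other hand, $[o\psi^j] \to [T_+(\psi)]$ and $\psi^{-j}x_0 \to \xi_-$. This contradicts (i). By symmetry, $[o\phi_L] \to [T_+(\psi)]$. Thus $(\phi_L)_L$ approaches $\psi$, and $\phi_L \in \mathcal{H}$ for large $L$ by Proposition \ref{prop:twoSided}. This is a contradiction. \qed

\section{Expansion factors}\label{section:galois}

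For $\phi \in \mathcal{H}$, put
\[
M^+(\phi) := M(\phi), \quad M^-(\phi) := M(c^{-1}\phi^{-1}c)^{\top}, \quad \rho(\phi) := \big(M^+(\phi), M^-(\phi)\big).
\]
Because of the transpose, $\rho : \mathcal{H} \to \GL_N(\Q)^2$ is a semigroup homomorphism. The matrix $M^\pm(\phi)$ is positive and integral, has odd determinant, and has Perron--Frobenius eigenvalue $\lambda(\phi^{\pm 1})$.

\subsection{Zariski density}

\begin{lem}\label{lem:mod2}
The reductions of $M^+(\mathcal{H})$ and $M^-(\mathcal{H})$ modulo $2$ both equal $\GL_N(\F_2)$.
\end{lem}

\begin{proof}
The action on $H_1(F_N; \F_2)$ maps $G$ onto $\GL_N(\F_2)$, and it maps the semigroup $\mathcal{H}$ onto a subgroup. Average the inequality in Definition \ref{dfn:Schottky} over lifts $g$ of all elements of $\GL_N(\F_2)$. We see that this subgroup contains more than half of the elements, so it is the whole group. Now apply Observation \ref{obs:matrix}.
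\end{proof}

\begin{lem}\label{lem:oneSide}
Each of $M^+(\mathcal{H})$ and $M^-(\mathcal{H})$ has Zariski dense image in $\PGL_N$.
\end{lem}

\begin{proof}
We first show that a conjugation-invariant subspace $\overline{W} \subseteq \Mat_N(\F_2)$ of dimension at least $2$ has dimension at least $N^2-1$. Take a non-scalar $X \in \overline{W}$ and a vector $u$ such that $u$ and $u' = Xu$ are independent. For a linear form $\xi$ with $\xi(u) = 0$, the matrix $1 + u\xi$ is its own inverse. As $N \ge 3$, we can choose $\xi \ne 0$ vanishing on both $u$ and $u'$. Then
\[
Y := (1 + u\xi) X (1 + u\xi) - X = u(\xi X) + u'\xi \in \overline{W}.
\]
Choose a form $\zeta$ with $\zeta(u) = 0$ and $\zeta(u') = 1$. We have $Yu = 0$ and $\zeta Y = \xi$, so $\overline{W}$ contains $(1+u\zeta)Y(1+u\zeta) - Y = u\xi$. The traceless matrices of rank one are all conjugate, and they span the traceless matrices. This proves the assertion.

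Now let $W \subseteq \Mat_N(\Q)$ be a subspace of dimension at least $2$ that is invariant under conjugation by $M^\pm(\mathcal{H})$. Consider its matrices with odd denominators. Their reductions modulo $2$ form a space of the same dimension, which is conjugation-invariant by Lemma \ref{lem:mod2}. So $\dim W \ge N^2-1$. If $W$ contains the identity, then $W = \Mat_N(\Q)$. Otherwise, the identity and the line orthogonal to $W$ for the trace form would span an invariant subspace of dimension $2$.

The Zariski closure of a subsemigroup of $\GL_N$ is a group. Let $\mathbf{L}$ be the closure of $\Q^\times M^\pm(\mathcal{H})$. It has dimension at least $2$, because a positive invertible matrix has infinite order in $\PGL_N$. Its Lie algebra is defined over $\Q$, and the previous paragraph shows that it is $\Mat_N$. Hence $\mathbf{L} = \GL_N$.
\end{proof}

\begin{prop}\label{prop:dense}
The image of $\rho(\mathcal{H})$ is Zariski dense in $\PGL_N \times \PGL_N$.
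\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{lem:oneSide} and Goursat's lemma, the closure is the graph of an algebraic automorphism of $\PGL_N(\C)$. So there are $X \in \GL_N(\C)$ and scalars $s(\phi)$ such that one of the following holds for all $\phi \in \mathcal{H}$:
\[
\textrm{(I)} \ \ M^-(\phi) = s(\phi)\, X M^+(\phi) X^{-1}, \qquad \textrm{(II)} \ \ M^-(\phi) = s(\phi)\, X \big(M^+(\phi)^{\top}\big)^{-1} X^{-1}.
\]

In case (I), comparing traces shows that $s(\phi)$ is rational. Comparing determinants shows that it is a ratio of odd integers. Hence the characteristic polynomials of $M^+(\phi)$ and $M^-(\phi)$ agree modulo $2$. By Observation \ref{obs:matrix} and Lemma \ref{lem:mod2}, each element of $\GL_N(\F_2)$ then has the same characteristic polynomial as its inverse. As $N \ge 3$, this fails for the companion matrix of $x^N + x + 1$.

Consider case (II). By Lemma \ref{lem:Schottky} and the pigeonhole principle, there exist $\alpha, \beta \in \Sg$ such that
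\begin{equation}\label{eqn:family}
\phi_t := \beta\theta_t\alpha \in \mathcal{H} \quad \textrm{for infinitely many $t \geq 1$.}
\end{equation}
Let $t$ range over these values, and let $\sigma_1 \ge \ldots \ge \sigma_N$ denote singular values. By \eqref{eqn:theta}, the matrix $M^+(\phi_t) = M(\beta)M(\theta_t)M(\alpha)$ has $\sigma_1 = O(t)$, $\sigma_2 = O(1)$ and $|\det| \ge 2t-1$. So its $\sigma_N$ is bounded away from $0$. As $N \ge 3$, its ratio $\sigma_{N-1}/\sigma_N$ is bounded. By (II), the ratio $\sigma_1/\sigma_2$ of $M^-(\phi_t)$ is bounded.

We now show that $\sigma_2(M^-(\phi_t))$ is bounded. The outer class of $f_t := c^{-1}\phi_t^{-1}c \in \Sg$ has the form $gD^{-t}g'$ for fixed $g$ and $g'$. Let $e$ be a cyclically reduced word representing $g(a_2)$. For a fixed cyclically legal word $w$, the word $f_t(w)$ is cyclically reduced. It is conjugate to a product of boundedly many factors, each of which is a fixed word or $e^{\pm t}$. So it is a concatenation of boundedly many subwords of these factors. It follows that $M(f_t)\langle w \rangle = \langle f_t(w) \rangle$ stays within bounded distance of the line $\R\langle e \rangle$. We apply this to $w = a_1, \ldots, a_r, a_1b$, whose vectors form a basis of $\R^N$. Then $M(f_t)$ is within bounded distance of a matrix of rank at most one, as required.

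Hence the matrices $M(f_t)$ are bounded. This is impossible, since the $f_t$ are infinitely many distinct automorphisms.
\end{proof}

\begin{cor}\label{cor:V}
There is a finite set $V \subseteq \mathcal{H}$, contained in one coset of $[G, G]$, such that:
\begin{enumerate}
\item $\det M^+$ and $\det M^-$ are constant on $V$, and $|\det M^+| \ge 3$ on $V$;
\item the elements $\rho(v)^{-1}\rho(v')$, for $v, v' \in V$, generate a Zariski dense subgroup $\Lambda$ of $\SL_N \times \SL_N$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{prop:dense}, the commutators $\rho(gh)^{-1}\rho(hg)$, for $g, h \in \mathcal{H}$, generate a Zariski dense subgroup $\Lambda_\infty$ of $\SL_N \times \SL_N$. Choose finitely many pairs $(g_i, h_i)$ whose commutators generate a group with Zariski closure of maximal dimension.

The identity component of this closure does not change when further pairs are added. So it is normalized by $\Lambda_\infty$, and is a product of some of the two factors. If it missed a factor, the projection of $\Lambda_\infty$ to that factor would be locally finite. Finite subgroups of $\SL_N(\Q)$ have bounded order, so the projection would be finite, which contradicts density. Thus the chosen commutators generate a dense subgroup.

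Form the list of all $g_i$ and $h_i$, together with one $\phi_t$ from \eqref{eqn:family} with $t \ge 2$. Let $V$ be the set of products of this list in all possible orders. Then $V$ lies in one coset of $[G,G]$, and (1) holds by \eqref{eqn:theta}. Comparing two products that differ only by ending in $g_ih_i$ or in $h_ig_i$ gives (2).
\end{proof}

\subsection{The sieve}

We follow the sieve method for groups developed in \cite{Riv08, LM12, JKZ13, LR14}. One new point requires care. Our matrices need not be invertible modulo any fixed odd prime, so the primes must be chosen after conditioning. The moment assumption is used only here.

For an integer $q$, let $\Sigma_q = \SL_N(\Z/q\Z)^2$.

\begin{fact}[\cite{Nor87, SGV12}]\label{fact:expander}
Suppose that a finite symmetric subset of $\SL_N(\Q)^2$ generates a Zariski dense subgroup. Then there exists $q_0$ such that, for each square-free $q$ coprime to $q_0$, its reduction modulo $q$ is defined and generates $\Sigma_q$. The resulting Cayley graphs form a family of expanders.
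\end{fact}

For a partition $\pi = (n_1, \ldots, n_s)$ of $N$, a matrix over $\F_p$ has \emph{type $\pi$} if its characteristic polynomial is square-free with irreducible factors of degrees $n_1, \ldots, n_s$. The next count is well known.

\begin{lem}\label{lem:local}
Let $p$ be a prime that is large in terms of $N$, and let $\delta \in \F_p^\times$. For each $\pi$, the proportion of matrices of type $\pi$ among those of determinant $\delta$ is at least $1/(2 \cdot N!)$.
\end{lem}

\begin{proof}
Embed $E = \prod_i \F_{p^{n_i}}$ in $\Mat_N(\F_p)$ by letting it act on itself. The norm is surjective, so $E$ has $\#E^\times/(p-1) \ge (p-1)^{N-1}$ elements of determinant $\delta$. Those with a repeated eigenvalue lie on a variety of dimension $N-2$ and bounded degree, so they number $O(p^{N-2})$. The others have type $\pi$ and centralizer $E^\times$, and each conjugacy class contains at most $N!$ of them. For large $p$, their conjugates therefore number at least
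\[
\frac{\#E^\times}{2(p-1)} \cdot \frac{1}{N!} \cdot \frac{\#\GL_N(\F_p)}{\#E^\times} = \frac{\#\SL_N(\F_p)}{2 \cdot N!}. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:sieve}
Let $V$ be as in Corollary \ref{cor:V}. There exist $\epsilon, C>0$ with the following property. Fix $h_1, \ldots, h_l \in \mathcal{H}$, let $v_1, \ldots, v_l$ be independent and uniform on $V$, and put $\phi = v_1h_1 \cdots v_lh_l$. Suppose that the integer $\Delta := \det M^+(\phi) \det M^-(\phi)$, which does not depend on the $v_i$, satisfies $\log|\Delta| \le e^{\epsilon l}$.

Then, with probability at least $1 - Ce^{-\epsilon l}$, the characteristic polynomials $\chi^\pm$ of $M^\pm(\phi)$ are irreducible and $\chi^+\chi^-$ has Galois group $\Sym_N \times \Sym_N$.
\end{prop}

\begin{proof}
Let $q_0$ be given by Fact \ref{fact:expander} for the generators of $\Lambda$. We may assume that $q_0$ is divisible by $\det M^\pm(v)$ for $v \in V$, and by all primes too small for Lemma \ref{lem:local}.

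Let $q$ be square-free and coprime to $q_0\Delta$. Then all $\rho(v)$ and $\rho(h_i)$ reduce to elements of $\GL_N(\Z/q\Z)^2$. Let $\mathcal{R}$ be the regular representation of this group, restricted to the functions with sum zero on each coset of the normal subgroup $\Sigma_q$. Put $\mathcal{M} = \frac{1}{\#V}\sum_{v \in V} \mathcal{R}(\rho(v))$. The positive semidefinite operator $\mathcal{M}^*\mathcal{M}$ is the average of $\mathcal{R}(\rho(v)^{-1}\rho(v'))$. As a representation of $\Sigma_q$, $\mathcal{R}$ has no nonzero invariant vector. By Fact \ref{fact:expander}, $\|\mathcal{M}\| \le e^{-\nu}$ for some $\nu>0$ that depends only on $V$.

The operators $\mathcal{R}(\rho(h_i))$ are unitary, so $\|\E[\mathcal{R}(\rho(\phi))]\| \le e^{-\nu l}$. The law of $\rho(\phi) \bmod q$ is supported on one coset of $\Sigma_q$. By Cauchy--Schwarz, its $\ell^1$-distance from the uniform measure on that coset is at most
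\begin{equation}\label{eqn:equi}
(\#\Sigma_q)^{1/2} e^{-\nu l} \le q^{N^2} e^{-\nu l}.
\end{equation}

Set $\epsilon = \nu/(8N^2)$. Let $\Pi$ be the set of primes $p \le e^{2\epsilon l}$ that do not divide $q_0\Delta$. The integer $\Delta$ has at most $2e^{\epsilon l}$ prime factors. So $\#\Pi \ge e^{\epsilon l}$ once $l$ is large in terms of $V$, which we may assume.

Fix two partitions $\pi^+, \pi^-$ of $N$. For $p \in \Pi$, let $E_p$ be the event that $M^+(\phi)$ and $M^-(\phi)$ have types $\pi^+$ and $\pi^-$ modulo $p$. Let $\gamma_p$ be the proportion of such pairs in the relevant coset of $\Sigma_p$. By Lemma \ref{lem:local}, $\gamma_p \ge \gamma := (2 \cdot N!)^{-2}$. For distinct $p, p' \in \Pi$, the bound \eqref{eqn:equi} and the Chinese remainder theorem give
\[
|\Prob(E_p) - \gamma_p| \le e^{-\nu l/2}, \qquad |\Prob(E_p \cap E_{p'}) - \gamma_p\gamma_{p'}| \le e^{-\nu l/2}.
\]
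Consequently,
\[
\E\Big[ \Big( \sum_{p \in \Pi} (1_{E_p} - \gamma_p) \Big)^2 \Big] \le \#\Pi + 3e^{-\nu l/2} (\#\Pi)^2.
\]
If no $E_p$ occurs, the square on the left is at least $\gamma^2(\#\Pi)^2$. This therefore has probability at most $\gamma^{-2}(e^{-\epsilon l} + 3e^{-\nu l/2})$.

So, with probability at least $1 - Ce^{-\epsilon l}$, every pair of partitions occurs at some prime. Then $\chi^+$ and $\chi^-$ are square-free, and the Galois group of $\chi^+\chi^-$ embeds in $\Sym_N \times \Sym_N$. By Dedekind's theorem, it meets every conjugacy class. No proper subgroup of a finite group does so. Hence it is the whole group, and in particular $\chi^\pm$ are irreducible.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:galois} and Corollary \ref{cor:mismatch}}

Apply Proposition \ref{prop:pivot}(1) to $\mathcal{H}$ and the set $V$ of Corollary \ref{cor:V}, and call the resulting constant $K_0$. On each part of $A_n$, the element $Z_n$ is conjugate to $\phi = v_1h_1 \cdots v_lh_l$ with $l \ge n/K_0$, and $\Delta$ is constant. Since $M^\pm(\phi)$ has spectral radius $\lambda(Z_n^{\pm 1})$, Inequality \eqref{eqn:lambdaBound} gives
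\[
\log|\Delta| \le N \big(\log\lambda(Z_n) + \log\lambda(Z_n^{-1})\big) \le N \sum_{i=1}^n d^{sym}(o, g_io).
\]
By Markov's inequality, the parts on which $\log|\Delta| > e^{\epsilon l}$ have total probability at most
\[
n \Prob\Big( d^{sym}(o, g_1o) > \frac{e^{\epsilon n/K_0}}{Nn} \Big) \le n (Nn)^{\eta} e^{-\eta\epsilon n/K_0} \E\big[d^{sym}(o, g_1o)^{\eta}\big].
\]
This decays exponentially. On the remaining parts we apply Proposition \ref{prop:sieve}, which proves (1) and (2).

When $\chi^+$ is irreducible, the norm of $\lambda(Z_n)$ is $\det M^+(\phi)$. It is odd, and its absolute value is at least $3^l$ by Corollary \ref{cor:V}(1). The element $Z_n^{-1}$ has the law of the $n$-th step of the walk driven by $g \mapsto \mu(g^{-1})$, which satisfies the same assumptions. This proves (3) and completes the proof of Theorem \ref{thm:galois}.

By (2), the splitting fields of $\chi^+$ and $\chi^-$ intersect in $\Q$. If $\lambda(Z_n)^i = \lambda(Z_n^{-1})^j$ for positive integers $i$ and $j$, this number is therefore rational. Then all roots of $\chi^+$ have the same modulus, which contradicts the Perron--Frobenius theorem. So $\log\lambda(Z_n)/\log\lambda(Z_n^{-1})$ is irrational, and it is transcendental by the Gelfond--Schneider theorem. This proves Corollary \ref{cor:mismatch}. \qed

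\begin{thebibliography}{KMPT22b}

\bibitem[AKB12]{AKB12} Y. Algom-Kfir and M. Bestvina. Asymmetry of Outer space. \emph{Geom. Dedicata} 156, 2012.

\bibitem[AKKP19]{AKKP19} Y. Algom-Kfir, I. Kapovich and C. Pfaff. Stable strata of geodesics in Outer space. \emph{Int. Math. Res. Not.}, 2019.

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. IH\'ES} 122, 2015.

\bibitem[BBFS19]{BBFS19} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto. Acylindrical actions on projection complexes. \emph{Enseign. Math.} 65, 2019.

\bibitem[BF14]{BF14} M. Bestvina and M. Feighn. Hyperbolicity of the complex of free factors. \emph{Adv. Math.} 256, 2014.

\bibitem[BFH97]{BFH97} M. Bestvina, M. Feighn and M. Handel. Laminations, trees, and irreducible automorphisms of free groups. \emph{Geom. Funct. Anal.} 7, 1997.

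\bibitem[BR15]{BR15} M. Bestvina and P. Reynolds. The boundary of the complex of free factors. \emph{Duke Math. J.} 164, 2015.

\bibitem[Cho22]{Cho22} I. Choi. Random walks and contracting elements III: Outer space and outer automorphism group. arXiv preprint, 2022.

\bibitem[Cho25]{Cho25} I. Choi. Acylindrically hyperbolic groups and counting problems. arXiv:2504.20985.

\bibitem[Coo87]{Coo87} D. Cooper. Automorphisms of free groups have finitely generated fixed point sets. \emph{J. Algebra} 111, 1987.

\bibitem[CL15a]{CL15a} T. Coulbois and M. Lustig. Long turns, INP's and indices for free group automorphisms. \emph{Illinois J. Math.} 59, 2015.

\bibitem[CL15b]{CL15b} T. Coulbois and M. Lustig. Index realization for automorphisms of free groups. \emph{Illinois J. Math.} 59, 2015.

\bibitem[DY26]{DY26} L. Ding and W. Yang. Growth gaps and exponential genericity in acylindrically hyperbolic groups. arXiv:2607.25578.

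\bibitem[GL95]{GL95} D. Gaboriau and G. Levitt. The rank of actions on $\R$-trees. \emph{Ann. Sci. \'Ecole Norm. Sup.} 28, 1995.

\bibitem[GM18]{GM18} V. Gadre and J. Maher. The stratum of random mapping classes. \emph{Ergodic Theory Dynam. Systems} 38, 2018.

\bibitem[Gou22]{Gou22} S. Gou\"ezel. Exponential bounds for random walks on hyperbolic spaces without moment conditions. \emph{Tunis. J. Math.} 4, 2022.

\bibitem[HM07]{HM07} M. Handel and L. Mosher. Parageometric outer automorphisms of free groups. \emph{Trans. Amer. Math. Soc.} 359, 2007.

\bibitem[JKZ13]{JKZ13} F. Jouve, E. Kowalski and D. Zywina. Splitting fields of characteristic polynomials of random elements in arithmetic groups. \emph{Israel J. Math.} 193, 2013.

\bibitem[KL10]{KL10} I. Kapovich and M. Lustig. Intersection form, laminations and currents on free groups. \emph{Geom. Funct. Anal.} 19, 2010.

\bibitem[KL11]{KL11} I. Kapovich and M. Lustig. Stabilizers of $\R$-trees with free isometric actions of $F_N$. \emph{J. Group Theory} 14, 2011.

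\bibitem[KMPT22a]{KMPT22a} I. Kapovich, J. Maher, C. Pfaff and S. J. Taylor. Random outer automorphisms of free groups: attracting trees and their singularity structures. \emph{Trans. Amer. Math. Soc.} 375, 2022. arXiv:1805.12382.

\bibitem[KMPT22b]{KMPT22b} I. Kapovich, J. Maher, C. Pfaff and S. J. Taylor. Random trees in the boundary of Outer space. \emph{Geom. Topol.} 26, 2022.

\bibitem[LL03]{LL03} G. Levitt and M. Lustig. Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space. \emph{J. Inst. Math. Jussieu} 2, 2003.

\bibitem[LM12]{LM12} A. Lubotzky and C. Meiri. Sieve methods in group theory I: powers in linear groups. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem[LR14]{LR14} A. Lubotzky and L. Rosenzweig. The Galois group of random elements of linear groups. \emph{Amer. J. Math.} 136, 2014.

\bibitem[MP16]{MP16} L. Mosher and C. Pfaff. Lone axes in outer space. \emph{Algebr. Geom. Topol.} 16, 2016.

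\bibitem[NPR14]{NPR14} H. Namazi, A. Pettet and P. Reynolds. Ergodic decompositions for folding and unfolding paths in Outer space. arXiv:1410.8870.

\bibitem[Nor87]{Nor87} M. V. Nori. On subgroups of $\GL_n(\F_p)$. \emph{Invent. Math.} 88, 1987.

\bibitem[Osi16]{Osi16} D. Osin. Acylindrically hyperbolic groups. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem[Pau89]{Pau89} F. Paulin. The Gromov topology on $\R$-trees. \emph{Topology Appl.} 32, 1989.

\bibitem[Riv08]{Riv08} I. Rivin. Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms. \emph{Duke Math. J.} 142, 2008.

\bibitem[SGV12]{SGV12} A. Salehi Golsefidy and P. P. Varj\'u. Expansion in perfect groups. \emph{Geom. Funct. Anal.} 22, 2012.

\end{thebibliography}

\end{document}
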